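# The algebraic Zarankiewicz theorem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le Quang-Ham proved a Szemerédi–Trotter bound for $K_{k,k}$-free algebraic graphs in $\mathbb F^2\times\mathbb F^2$ over an arbitrary field. We extend this to $\mathbb F^d\times\mathbb F^e$ for all $d,e\ge2$. In characteristic zero, and in characteristic $p$ when one vertex class has at most $p$ elements, we obtain the real exponents of Fox, Pach, Sheffer, Suk and Zahl with no $\varepsilon$ loss. If $\min(d,e)=2$, the only correction in characteristic $p$ is the necessary term $mn/p$. This gives the Pach–Sharir exponents for $s$-parameter families of plane curves over every field.

## 1. Introduction

Let $\mathbb F$ be a field of characteristic $p$, with $p=\infty$ and $1/p=0$ in characteristic zero. Let $P\subset\mathbb F^d$ and $Q\subset\mathbb F^e$ have sizes $m$ and $n$. A bipartite graph $E\subset P\times Q$ has *complexity at most $t$* if adjacency is a Boolean combination of at most $t$ polynomial equations of degree at most $t$. For $d,e\ge2$ put
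$$Z_{d,e}(m,n)=m^{\frac{e(d-1)}{de-1}}\,n^{\frac{d(e-1)}{de-1}}+m+n .$$

### Previous results

Suppose that $E$ is $K_{k,k}$-free and has bounded complexity.

* Over $\mathbb R$, Fox, Pach, Sheffer, Suk and Zahl [FPSSZ] proved $|E|\lesssim Z_{d,e}(m,n)$, with a loss of $m^\varepsilon$ unless $d=e=2$. Tidor and Yu [TY] removed the loss. Both results allow inequalities and use real polynomial partitioning.
* Over arbitrary fields, Milojević, Sudakov and Tomon [MST] proved $|E|\lesssim m^{1-1/d}n+m$. For $d=e$ and $m=n$ this is $n^{2-1/d}$, whereas the real bound is $n^{2-2/(d+1)}$.
* Lewko [L] proved the point–line bound $(mn)^{2/3}+m+n+mn/p$; see also Miao and Xie [MX]. Le Quang-Ham [LQH] extended it to all algebraic graphs with $d=e=2$, and to components of two-parameter families of curves.
* Over $\mathbb C$ there are the power savings of Elekes and Szabó [ES]. There are also bounds with $\varepsilon$ losses for transverse varieties [ST], plane curves [SSZ] and hyperplanes [DS]. To my knowledge, the bound $Z_{d,e}$ was not known over $\mathbb C$ for any $(d,e)\ne(2,2)$.
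* Power savings for fields having a valuation with finite residue field appear in [BM, T]. Their constants depend on the residue field.

### New results

**Theorem 1.** Let $d,e\ge2$, $P\subset\mathbb F^d$ and $Q\subset\mathbb F^e$. If $E\subset P\times Q$ is $K_{k,k}$-free and has complexity at most $t$, then
$$|E|\lesssim_{d,e,t,k} Z_{d,e}(m,n)+\frac{mn}{p}+n\Big(\frac{m^{e-1}}{p}\Big)^{\frac{d-1}{de-d-1}}. \tag{1}$$
In particular:

**(a)** If $\mathbb F$ has characteristic zero, or if $\min(m,n)\le p$, then $|E|\lesssim Z_{d,e}(m,n)$.

**(b)** If $\min(d,e)=2$, then $|E|\lesssim Z_{d,e}(m,n)+mn/p$.

**(c)** If $d=e$ and $m=n$, then $|E|\lesssim n^{2d/(d+1)}$ for $n\le p^{1+1/d}$, and
$$|E|\lesssim n^{2-1/d}\,(n/p^d)^{\frac{d-1}{d(d^2-d-1)}}\qquad\text{for } p^{1+1/d}\le n\le p^d .$$

The case $d=e=2$ is the main estimate of [LQH]. Part (c) saves a power over [MST] throughout the range $n\le p^{d-\varepsilon}$.

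We prove the following more precise form.

**Theorem 2.** There is an integer $C=C(d,e,t)$ such that, under the hypotheses of Theorem 1,
$$|E|\le C\left(K^{\frac{d+e-2}{de-1}}m^{\frac{e(d-1)}{de-1}}n^{\frac{d(e-1)}{de-1}}+K(m+n)+\frac{mn}{p}+Kn\Big(\frac{(m/K)^{e-1}}{p}\Big)^{\frac{d-1}{de-d-1}}\right) \tag{2}$$
with $K=(2k)^C$. If $E$ is the common zero set of its defining polynomials, one may take $K=k$.

The same holds, with $C$ also depending on $D$, if $P\subset\mathbb F^D$ lies in an algebraic set of dimension at most $d$ and degree at most $t$.

For systems of equations in characteristic zero with $d=e$ and $m=n\ge k$, this gives $k^{2/(d+1)}n^{2d/(d+1)}$. That matches the dependence on $k$ in the real bound of [TY].

**Corollary 3.** Let $s\ge2$, and let $f\in\mathbb F[y_1,y_2,\alpha_1,\dots,\alpha_s]$ have degree at most $t$. Take $m$ points of $\mathbb F^2$ and $n$ distinct geometrically irreducible curves, each a component of a nonzero member $f(\,\cdot\,;\alpha)$. The number of incidences is
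$$O_{s,t}\Big(m^{\frac{s}{2s-1}}n^{\frac{2s-2}{2s-1}}+m+n+\frac{mn}{p}\Big).$$

The case $s=2$ is the estimate of [LQH, Theorem 1.2]. That paper notes that three-parameter families, such as all circles, need a separate theorem. For irreducible circles, vertical parabolas and graphs of Möbius maps, our main term is $m^{3/5}n^{4/5}$. Thus for $r\ge C(1+m/p)$ there are $O(m^3/r^5+m/r)$ such curves containing $r$ of the points. Fixing one point and applying Lewko's theorem, as is done for Möbius maps in [Z], gives $O(m^3/r^4+m^2/r^2)$.

Corollary 3 is sharp whenever $m\le p^2$, $n\le p^s$ and $m^{s-1}n\ge p^{2s-1}$. In this range $mn/p$ is the largest term. Random points of $\mathbb F_p^2$ and random graphs of polynomials of degree less than $s$ have $mn/p$ incidences in expectation.

**Limitations.** I do not know whether the last term of (1) is needed when $d,e\ge3$. For points and planes in $\mathbb F^3$, Rudnev's theorem [R] covers a wider range of $p$. Over $\mathbb R$, Sharir and Zahl [SZ] have better exponents than Corollary 3 when $s\ge3$. Unlike [LQH], we do not track the dependence on $t$.

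### Method

We use integers $J$ and $B$, which play the roles of the cell size and the degree in a real polynomial partition. Consider polynomials of bidegree about $(J,JB)$. Ask them to vanish to order about $J$ at each edge $(x,y)$, along the hypersurface corresponding to $x$. Proposition 4.3 gives a lower bound for the rank of these linear conditions. If the graph has too many edges, random sampling gives a smaller upper bound.

Interpolation combined with contact along the fibres is Lewko's idea [L]. We replace his planar contact estimate by a stabilization argument of the kind used in Philippon's zero estimates [P] and Faltings's product theorem [Fa]. Lemma 2.1 is the Bézoutian argument of Scheja and Storch [SS], and Lemma 2.2 is a bigraded variant of a theorem of Chardin and Philippon [CP]. The use of densest varieties is in the spirit of Walsh [Wa], and the sampling resembles the degree reduction of Guth and Katz [GK].

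## 2. Algebraic tools

We work over $\Bbbk=\overline{\mathbb F}$, with variables $x\in\Bbbk^D$ and $y\in\Bbbk^e$, and put $N=D+e$. From now on, constants depend only on $D,d,e,t$.

A *variety* is an irreducible algebraic set. We write $\mathbf V(\cdot)$ for a zero set. If an algebraic set $V$ has components $V_i$, put
$$\deg V=\sum_i\deg V_i,\qquad \operatorname{vol}_B V=\sum_i B^{\dim V_i}\deg V_i .$$
Let $\operatorname{hf}(A,a)$ be the dimension of the space of functions on a set $A$ given by polynomials of degree at most $a$. A finite set $A$ is *$a$-independent* if $\operatorname{hf}(A,a)=|A|$.

We use four standard facts.

**(F1)** Bézout's inequality: $\deg(V\cap V')\le\deg V\deg V'$ [Fu, §12.3]. In particular, if $S$ has degree at most $a$ and does not vanish identically on a variety $V$, then
$$\operatorname{vol}_B(V\cap\mathbf V(S))\le(a/B)\operatorname{vol}_BV.$$

**(F2)** Suppose $r$ polynomials in $r$ variables over any field have an isolated zero at a closed point. The dimension of the local algebra over that field is at most the product of their degrees [Fu, §12.3].

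**(F3)** A variety $V$ of dimension $r$ satisfies $\operatorname{hf}(V,a)\le\binom{a+r}{r}\deg V$ [C]. Hence $\operatorname{hf}(V,a)\lesssim\operatorname{vol}_aV$ for every algebraic set $V$ and $a\ge1$.

**(F4)** Let $U_1,\dots,U_N$ have an isolated common zero at $\xi\in\Bbbk^N$, and write $U_i=\sum_jU_{ij}(z_j-\xi_j)$. Then $\det(U_{ij})$ generates the socle of $\mathcal O_\xi/(U_1,\dots,U_N)$, and so is nonzero there [Wi, SS].

For positive integers $a,b$, let $\Pi_{a,b}$ be the space of polynomials of degree at most $a$ in $x$ and at most $b$ in $y$. Its nonconstant monomials embed $\Bbbk^N$ in an affine space. Let $\deg_{a,b}T$ be the degree of a variety $T$ in this embedding. If $\dim T=r$, then $r$ general members of $\Pi_{a,b}$ have exactly $\deg_{a,b}T$ common zeros on $T$, and $\deg_{ja,jb}T=j^r\deg_{a,b}T$.

**Lemma 2.1.** Let $U_1,\dots,U_N\in\Pi_{a,b}$. Let $\mathcal A$ be the product of the algebras $\mathcal O_\xi/(U_1,\dots,U_N)$ over their isolated common zeros $\xi$. Then $\Pi_{Na,Nb}\to\mathcal A$ is surjective.

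*Proof.* Changing one variable at a time, write
$$U_i(z)-U_i(w)=\sum_jU_{ij}(z,w)(z_j-w_j),$$
where $U_{ij}$ has bidegree at most $(a,b)$ in $z=(x,y)$. Let $\Delta$ be the image of $\det(U_{ij})$ in $\mathcal A\otimes\mathcal A$. Cramer's rule gives $(z_j-w_j)\Delta=0$. The coordinates generate $\mathcal A$, so the map
$$\theta:\operatorname{Hom}_\Bbbk(\mathcal A,\Bbbk)\to\mathcal A,\qquad \theta(\phi)=(1\otimes\phi)\Delta,$$
is $\mathcal A$-linear.

A nonzero kernel would contain a simple submodule. Such a submodule is spanned by evaluation at some $\xi$. But $\theta$ sends this functional to $\Delta(z,\xi)$, which is nonzero by (F4). So $\theta$ is injective, hence surjective. Its image lies in the image of $\Pi_{Na,Nb}$. ∎

If $\mathfrak q$ is primary to the ideal $I(T)$ of a variety $T$, its *length* is the length of $\mathcal O_T/\mathfrak q\mathcal O_T$, where $\mathcal O_T=\Bbbk[x,y]_{I(T)}$.

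**Lemma 2.2.** Let $\mathcal V\subset\Pi_{a,b}$ be a subspace, and let $\mathcal T$ be a set of $r$-dimensional components of $\mathbf V(\mathcal V)$. For $T\in\mathcal T$, let $\mathfrak q_T\supset\mathcal V$ be an $I(T)$-primary ideal of length $\ell_T$. Then $\Pi_{Na,Nb}\cap\bigcap_T\mathfrak q_T$ has codimension at least $\sum_T\ell_T\deg_{a,b}T$ in $\Pi_{Na,Nb}$.

*Proof.* Choose $U_1,\dots,U_{N-r}\in\mathcal V$ successively, so that every component of $\mathbf V(U_1,\dots,U_j)$ containing a member of $\mathcal T$ has dimension $N-j$. For $j<N-r$ no such component lies in $\mathbf V(\mathcal V)$, so a general choice of $U_{j+1}$ works. Each $T\in\mathcal T$ is then a component of $\mathbf V(U_1,\dots,U_{N-r})$.

Choose general $U_{N-r+1},\dots,U_N\in\Pi_{a,b}$. They have $\deg_{a,b}T$ common zeros $\xi$ on $T$. None lies on another component of $\mathbf V(U_1,\dots,U_{N-r})$, so each is an isolated zero of $U_1,\dots,U_N$.

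At $\xi$, the last $r$ polynomials form a system of parameters of $\mathcal O_\xi/\mathfrak q_T$. The length of
$$\mathcal A_\xi=\mathcal O_\xi/(\mathfrak q_T,U_{N-r+1},\dots,U_N)$$
is at least their Hilbert–Samuel multiplicity. By the associativity formula, this is at least $\ell_T$.

By Lemma 2.1, $\Pi_{Na,Nb}$ surjects onto $\prod_\xi\mathcal A_\xi$. This map kills every element of $\bigcap_T\mathfrak q_T$. ∎

**Lemma 2.3 (stabilization).** Let $Y_0\supset\dots\supset Y_{N+1}$ be algebraic subsets of $\Bbbk^N$, all containing a variety $\Lambda$. For some $i\le N$, the sets $Y_i$ and $Y_{i+1}$ have a common component containing $\Lambda$.

*Proof.* Let $r_i\in\{0,\dots,N\}$ be the largest dimension of a component of $Y_i$ containing $\Lambda$. This sequence is nonincreasing, so $r_i=r_{i+1}$ for some $i$. A component of $Y_{i+1}$ attaining $r_{i+1}$ is then a component of $Y_i$. ∎

**Lemma 2.4.** There is an integer $C_1=C_1(e)\ge1$ with the following property. For every integer $B\ge1$, every finite $R\subset\Bbbk^e$ is covered by varieties $V$ with
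$$\sum_V\operatorname{vol}_BV\le C_1\operatorname{hf}(R,C_1B).$$

*Proof.* We use Lemmas 2.2 and 2.3 with no $x$ variables. For $0\le i\le e+1$, let $\mathcal V_i$ be the space of polynomials of degree at most $e^iB$ vanishing on $R$. Each point of $R$ lies on a common component $V$ of $\mathbf V(\mathcal V_i)$ and $\mathbf V(\mathcal V_{i+1})$, for some $i\le e$.

Fix $i$ and $\dim V$, and apply Lemma 2.2 to $\mathcal V_i$ and the ideals $I(V)$. These ideals contain $\mathcal V_{i+1}$, so $\sum_V\operatorname{vol}_BV\le\operatorname{hf}(R,e^{i+1}B)$. Sum over the $(e+1)^2$ choices of $i$ and $\dim V$. ∎

## 3. Combinatorial preparation

### 3.1 Reduction to a standard setting

In the *standard setting* we have finite sets $P\subset\Bbbk^D$ and $Q\subset\Bbbk^e$, an integer $K\ge1$, polynomials $f,g,h$ of degree at most $t$, and
$$E\subset G:=\{(x,y)\in P\times Q: f(x,y)=0,\ h(x,y)\ne0\}.$$
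For any set $H$ of pairs, write $H_y=\{x:(x,y)\in H\}$. We assume:

**(S1)** If $P_0\subset P$, $Q_0\subset Q$ and $f$ vanishes on $P_0\times Q_0$, then $|G\cap(P_0\times Q_0)|\le K(|P_0|+|Q_0|)$.

**(S2)** Each $E_y$ lies in an algebraic set of dimension at most $d-1$ and degree at most $t$.

**(S3)** On $E$ we have $g=0$ and $g_e:=\partial g/\partial y_e\ne0$.

These conditions survive deleting edges from $E$ or vertices from $Q$.

**Lemma 3.1.** To prove Theorem 2, it suffices to prove (2) in the standard setting.

*Proof.* If $p\le t$, then $|E|\le t\,mn/p$. So assume $p>t$.

Split the graph into at most $2^t$ parts according to which defining polynomials vanish. For one part $G$, let $h$ be the product of the nonvanishing polynomials, and let $f$ be a general linear combination of the vanishing ones. On the finite set $P\times Q$ we then have $G=\{f=0,\ h\ne0\}$, and $G$ is $K_{k,k}$-free.

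For a system of equations we have $h=1$. Any rectangle as in (S1) then has a side of size less than $k$, so (S1) holds with $K=k$.

In general, let $\omega=\binom{e+t^2}{e}$. We claim that fewer than $(2k)^\omega$ vertices of $P_0$ have at least $k$ neighbours in $Q_0$. This gives (S1) for all $K\ge(2k)^\omega$.

Suppose the claim fails. Choose a space $\mathcal U$ of polynomials in $y$, of least dimension $r$, containing $h(x,\cdot)$ for at least $(2k)^r$ such vertices $x$. These polynomials are nonzero, so $r\ge1$. Take $k$ neighbours $y\in Q_0$ of one of these vertices. Evaluation at each $y$ is nonzero on $\mathcal U$. By minimality, each $y$ is nonadjacent to fewer than $(2k)^{r-1}$ of these vertices. The $k$ chosen points therefore have at least $k$ common neighbours, a contradiction.

Let $X\supset P$ be the given algebraic set of dimension at most $d$. For each component $X'$ of $X$, discard the edges $(x,y)$ with $x\in X'$ and $f(\cdot,y)\equiv0$ on $X'$. Also discard the edges with $f(x,\cdot)\equiv0$. By (S1), this discards $O(K(m+n))$ edges. By (F1), condition (S2) now holds with degree $t^2$.

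At a remaining edge, $f(x,\cdot)$ vanishes at $y$ to some order between $1$ and $t<p$. Hence some partial derivative $g=\partial_y^\gamma f$ vanishes at the edge while some $\partial g/\partial y_j$ does not. Split the edges according to the $O(1)$ choices of $(\gamma,j)$. In each class, relabel so that $j=e$, and replace $t$ by $t^2$. ∎

We remain in the standard setting until (2) is proved.

### 3.2 Blocks

Let $M\ge t$ be an integer. An *$M$-block at $y$* consists of a variety $\Gamma\subset\Bbbk^D$ and a set $A\subset E_y\cap\Gamma$ such that:

* $|A|\ge4K$;
* every polynomial of degree at most $M$ that is not identically zero on $\Gamma$ vanishes on at most $|A|/3$ points of $A$.

The edges of the block are the pairs in $A\times\{y\}$.

Call $y'\in Q$ *full* on a variety $\Gamma$ if $f(\cdot,y')\equiv0$ and $h(\cdot,y')\not\equiv0$ on $\Gamma$. A vertex is full on the variety of each of its own blocks.

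**Lemma 3.2.** All but $O(KM^{d-1})$ of the edges at any $y$ can be partitioned into $M$-blocks. At most $4K$ vertices of $Q$ are full on the variety of any block.

*Proof.* Let $A_0\subset E_y$ be the set of points not yet assigned, and suppose $|A_0|\ge4Kt(3M)^{d-1}$. Choose a variety $\Gamma$ maximizing
$$\lambda=|A_0\cap\Gamma|/\operatorname{vol}_{3M}\Gamma .$$
The maximum exists because the numerator is a bounded integer and the denominator is a positive integer. By (S2), $\lambda\ge4K$. Put $A=A_0\cap\Gamma$.

If $S$ has degree at most $M$ and is not identically zero on $\Gamma$, then maximality and (F1) give
$$|A\cap\mathbf V(S)|\le\lambda\operatorname{vol}_{3M}(\Gamma\cap\mathbf V(S))\le|A|/3 .$$
So $(A,\Gamma)$ is a block. Remove $A$ and repeat.

Suppose $q$ vertices are full on $\Gamma$. Each has at least $2|A|/3$ neighbours in $A$ in the graph $G$. By (S1),
$$\tfrac23q|A|\le K|A|+Kq\le K|A|+\tfrac14q|A| .$$
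Hence $q\le4K$. ∎

**Lemma 3.3.** Let $J\ge1$ be an integer, and let $Q_0\subset Q$ have at most $32KJ$ elements. Then $|E\cap(P\times Q_0)|\lesssim Km+K^2J^d$.

*Proof.* Form $8tJ$-blocks at the vertices of $Q_0$. This leaves $O(K^2J^d)$ edges over.

Put each vertex of $Q_0$ in a random set $R$ independently with probability $1/(16K)$. Call a block $(A,\Gamma)$ at $y$ *good* if $y\in R$, no other vertex of $R$ is full on $\Gamma$, and $|R\setminus\{y\}|\le8J$. Given $y\in R$, each of the last two conditions fails with probability at most $1/4$. So each block is good with probability at least $1/(32K)$.

Consider a good block and $y'\in R\setminus\{y\}$. Either $f(\cdot,y')\not\equiv0$ on $\Gamma$, or $y'$ has no neighbour in $\Gamma$. The product of the polynomials $f(\cdot,y')$ of the first kind has degree at most $8tJ$. So at least $2|A|/3$ points of $A$ have $y$ as their only neighbour in $R$.

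The good blocks therefore have at most $3m/2$ edges in total. Taking expectations, all the blocks together have at most $48Km$ edges. ∎

## 4. The rank of the contact conditions

Fix positive integers $J,b$ with
$$Jb^{e-1}\le c_1p, \tag{3}$$
where $c_1\in(0,1]$ is a small constant determined in Lemma 4.2.

On $\Bbbk[x,y][1/g_e]$ define the derivations
$$\delta_j=\frac{\partial}{\partial y_j}-\frac{\partial g/\partial y_j}{g_e}\,\frac{\partial}{\partial y_e}\qquad(1\le j\le e-1).$$
They kill $g$ and the $x$ variables. They commute, because each commutator kills $x,y_1,\dots,y_{e-1}$ and $g$.

For a multi-index $\gamma$, put $S^{[\gamma]}=g_e^{2|\gamma|}\delta^\gamma S$. By the quotient rule and induction,
$$S\in\Pi_{a',b'}\ \Longrightarrow\ S^{[\gamma]}\in\Pi_{a'+2t|\gamma|,\ b'+2t|\gamma|}. \tag{4}$$
Say that $S$ has *order at least $l$* at $z\in E$ if $\delta^\gamma S(z)=0$ for all $|\gamma|<l$. By the Leibniz rule, $S^{[\gamma]}$ then has order at least $l-|\gamma|$ at $z$.

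Define $L_i$ and $a_i$, for $0\le i\le N+1$, by
$$L_i=(N+2-i)J,\qquad a_0=tL_0,\qquad a_{i+1}=Na_i+2tJ .$$
Put
$$L=L_0,\qquad a=a_{N+1},\qquad M=a+2tL,\qquad \nu=L^{e-1},\qquad \mathcal S=\Pi_{a,ab}.$$
Each of $L_i$, $a_i$ and $M$ is a constant multiple of $J$. If $S\in\mathcal S$ and $|\gamma|<L$, then $S^{[\gamma]}\in\Pi_{M,Mb}$.

For $H\subset E$, let $\operatorname{rk}H$ be the dimension of the span of the functionals
$$\mathcal S\to\Bbbk,\qquad S\mapsto S^{[\gamma]}(z)\qquad(z\in H,\ |\gamma|<L).$$
Each edge supplies at most $\nu$ functionals.

### 4.1 An upper bound at one vertex

**Lemma 4.1.** Let $x\in P$, and let $W\subset\Bbbk^e$ be a variety on which $f(x,\cdot)\not\equiv0$. Then
$$\operatorname{rk}\big(E\cap(\{x\}\times W)\big)\lesssim\nu\operatorname{vol}_b(W)/b .$$

*Proof.* By (F1), the set $W\cap\mathbf V(f(x,\cdot),g(x,\cdot))$ has $\operatorname{vol}_b$ at most $t^2\operatorname{vol}_b(W)/b$. Let $V$ be a component containing a neighbour of $x$, and put $r=\dim V$. We keep $x$ fixed and omit it from the notation.

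The vector fields with coefficients in $\Bbbk(V)$ that are tangent to $V$ form an $r$-dimensional space. They kill $g$, so they lie in the span of the $\delta_j$. Choose a set $I$ of $e-1-r$ indices such that, along $V$, every $\delta_j$ has the form
$$\delta_j=\theta_j+\sum_{i\in I}c_{ij}\delta_i,$$
with $\theta_j$ tangent to $V$ and $c_{ij}\in\Bbbk(V)$.

Suppose $\delta^\gamma S$ vanishes on $V$ for all $\gamma$ supported in $I$ with $|\gamma|<L$. We claim that it then vanishes on $V$ for all $|\gamma|<L$. Induct on $\sum_{j\notin I}\gamma_j$, writing $\delta^\gamma=\delta_j\delta^{\gamma'}$ with $j\notin I$. By induction, $\delta^{\gamma'}S$ and the functions $\delta_i\delta^{\gamma'}S$, $i\in I$, vanish on $V$. The displayed identity proves the claim.

By (F3), the edges in $\{x\}\times V$ therefore have rank at most
$$L^{e-1-r}\operatorname{hf}(V,Mb)\lesssim\nu\operatorname{vol}_bV .$$
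Sum over $V$. ∎

### 4.2 A multiplicity estimate

Let $T\subset\mathbf V(g)$ be a variety on which $g_e\not\equiv0$. Let $\Sigma_T$ be the closure of its projection to $\Bbbk^D$, and define
$$\mathfrak q_T=\{S\in\Bbbk[x,y]:\ \delta^\gamma S|_T=0\text{ for all }|\gamma|<J\}.$$
The next lemma is the only place where (3) is used directly.

**Lemma 4.2.** The set $\mathfrak q_T$ is an $I(T)$-primary ideal. If $T$ is a component of $\mathbf V(\mathcal V)$ for some subspace $\mathcal V\subset\mathcal S\cap\mathfrak q_T$, then its length satisfies
$$\ell_T\gtrsim J^{\,e-1-\dim T+\dim\Sigma_T}.$$

*Proof.* Write $\Sigma=\Sigma_T$ and $s=\dim T-\dim\Sigma$. Let $\mathfrak m$ be the maximal ideal of $\mathcal O_T$. Since $J\le p$, the formula
$$\tau(S)=\sum_{|\gamma|<J}\frac{\delta^\gamma S|_T}{\gamma!}\,\zeta^\gamma$$
defines a ring homomorphism $\tau:\mathcal O_T\to\Bbbk(T)[\zeta_1,\dots,\zeta_{e-1}]/(\zeta)^J$. We have $\mathfrak m^J\subset\ker\tau\subset\mathfrak m$, and $\mathfrak q_T$ is the contraction of $\ker\tau$. So $\mathfrak q_T$ is primary, and $\ell_T$ is the length of $\mathcal O_T/\ker\tau$.

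Let $\rho$ be the dimension over $\Bbbk(T)$ of the span of the linear forms $\sum_j(\delta_jU)|_T\,\zeta_j$, for $U\in I(T)$. Filter $\mathcal O_T$ by the ideals $\tau^{-1}((\zeta)^i)$. For $i<J$, the $i$th quotient embeds $\Bbbk(T)$-linearly in the forms of degree $i$. Its image contains all products of $i$ of these linear forms. Hence
$$\ell_T\ge\binom{J-1+\rho}{\rho}\ge\frac{J^\rho}{\rho!}. \tag{5}$$
Put $\sigma=e-1-s-\rho$. It remains to rule out $\sigma\ge1$.

The derivations of $\Bbbk(T)$ over $\Bbbk(\Sigma)$ are the vector fields $\sum_jv_j\,\partial/\partial y_j$, with $v_j\in\Bbbk(T)$, that kill $I(T)$ along $T$. Since $g\in I(T)$, they are combinations of the $\delta_j$. They therefore form a space of dimension $e-1-\rho=s+\sigma$.

Choose $s$ of the $y$ coordinates forming a transcendence basis of $\Bbbk(T)$ over $\Bbbk(\Sigma)$. Let $\Bbbk'$ be the field they generate over $\Bbbk(\Sigma)$. The finite extension $\Bbbk(T)/\Bbbk'$ has at least $\sigma$ independent derivations. If $\sigma\ge1$, it follows that $p<\infty$ and
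$$[\Bbbk(T):\Bbbk']\ge[\Bbbk(T):\Bbbk'\,\Bbbk(T)^p]\ge p^\sigma . \tag{6}$$

Consider $\mathcal O'=\mathcal O_T/I(\Sigma)\mathcal O_T$. It is the localization, at a maximal ideal, of the polynomial ring over $\Bbbk'$ in the other $e-s$ coordinates. Its residue field is $\Bbbk(T)$.

The element $g$ lies in the maximal ideal of $\mathcal O'$. It is nonzero there, since otherwise $g_e$ would vanish on $T$. Because $T$ is a component of $\mathbf V(\mathcal V)$, no other prime of $\mathcal O'$ contains $\mathcal V$. So general elements $U_1,\dots,U_{e-s-1}$ of $\mathcal V$ extend $g$ to a system of parameters of $\mathcal O'$.

The ideal $\ker\tau$ contains $I(\Sigma)$, $g$ and $\mathcal V$. Thus $\mathcal O_T/\ker\tau$ is a quotient of $\mathcal O'/(g,U_1,\dots,U_{e-s-1})$. Applying (F2) over $\Bbbk'$ gives
$$\ell_T\,[\Bbbk(T):\Bbbk']\le t(ab)^{e-s-1}\lesssim J^{\rho+\sigma}b^{e-1}.$$
With (5) and (6), this yields $p/J\le(p/J)^\sigma\lesssim b^{e-1}$. That contradicts (3) if $c_1$ is small enough. ∎

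### 4.3 The lower bound

**Proposition 4.3.** Let $H\subset E$ and $Q_H=\{y:H_y\ne\emptyset\}$. Suppose that:

**(H1)** $Q_H$ is a union of $J$ sets, each $(b-1)$-independent.

**(H2)** For every edge $z=(x,y)\in H$ there is a variety $\Gamma_z\ni x$ with two properties. Every polynomial of degree at most $M$ vanishing on $H_y$ vanishes on $\Gamma_z$, and no vertex of $Q_H\setminus\{y\}$ is full on $\Gamma_z$.

Then, for a constant $c_0\in(0,1]$,
$$\operatorname{rk}H\ge c_0\,\nu\sum_{y\in Q_H}\operatorname{hf}(H_y,M).$$

*Proof.* **Step 1: stable components.** For $0\le i\le N+1$, let $\mathcal V_i$ consist of the polynomials in $\Pi_{a_i,a_ib}$ of order at least $L_i$ at every edge of $H$. These spaces increase with $i$. They all contain $g$ and $f^L$.

By (H2), each $\mathbf V(\mathcal V_i)$ contains $\Gamma_z\times\{y\}$ for every $z=(x,y)\in H$. Lemma 2.3 gives an index $i\le N$ and a variety
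$$T(z)\supset\Gamma_z\times\{y\}$$
that is a component of both $\mathbf V(\mathcal V_i)$ and $\mathbf V(\mathcal V_{i+1})$. On $T(z)$ we have $f\equiv g\equiv0$ and $g_e\not\equiv0$. Let $\mathcal T$ be the set of distinct varieties $T(z)$, and fix one such index $i$ for each.

**Step 2: their total degree is bounded by the rank.** Consider the $T\in\mathcal T$ with a given index $i$ and dimension $r$. Suppose $S\in\Pi_{Na_i,Na_ib}$ has order at least $L_i$ at every edge of $H$. By (4), $S^{[\gamma]}\in\mathcal V_{i+1}$ whenever $|\gamma|<J$. Hence $S\in\mathfrak q_T$ for each of these $T$.

This has two consequences. First, $\mathcal V_i\subset\mathfrak q_T$. Second, $\Pi_{Na_i,Na_ib}\cap\bigcap_T\mathfrak q_T$ has codimension at most $\operatorname{rk}H$ in $\Pi_{Na_i,Na_ib}$. Lemma 2.2 now gives
$$\operatorname{rk}H\ge\sum_T\ell_T\,a_i^{\,r}\deg_{1,b}T .$$
Apply Lemma 4.2, use $a_i\ge J$, and sum over $i$ and $r$. We obtain
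$$\operatorname{rk}H\gtrsim J^{e-1}\sum_{T\in\mathcal T}J^{\dim\Sigma_T}\deg_{1,b}T. \tag{7}$$

**Step 3: the fibres of one component.** Fix $T\in\mathcal T$ and write $\Sigma=\Sigma_T$. Let $Q(T)$ be the set of $y$ such that $T=T(z)$ for some edge $z$ at $y$. We claim that
$$\sum_{y\in Q(T)}\operatorname{vol}_JT_y\lesssim J^{\dim\Sigma}\deg_{1,b}T. \tag{8}$$

Let $R\subset\Bbbk^e$ be $(b-1)$-independent. Let $Y$ be the zero set of all polynomials of degree at most $b$ that vanish on $R$. Each $\eta\in R$ is isolated in $Y$. Indeed, if $\chi$ has degree at most $b-1$ and restricts on $R$ to the indicator of $\eta$, then the polynomials $\chi(y)(y_j-\eta_j)$ vanish on $Y$.

So the components of the sets $T_y\times\{y\}$, $y\in R$, are components of $T\cap(\Bbbk^D\times Y)$. In the embedding defined by $\Pi_{1,b}$, this intersection is a linear section of $T$, and each $\Bbbk^D\times\{y\}$ is embedded affine-linearly. By (F1),
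$$\sum_{y\in R}\deg T_y\le\deg_{1,b}T. \tag{9}$$

If $T_y\ne\Sigma$, then $\dim T_y\le\dim\Sigma-1$. By (9) and (H1), these fibres contribute at most $J\cdot J^{\dim\Sigma-1}\deg_{1,b}T$ to (8).

Now let $\eta_1,\dots,\eta_q$ be the vertices of $Q(T)$ whose fibre equals $\Sigma$. For each $\eta_j$, choose an edge $z$ at $\eta_j$ with $T(z)=T$, and put $\Gamma_j=\Gamma_z\subset\Sigma$.

Every $f(\cdot,\eta_l)$ vanishes on $\Sigma$. So (H2) forces $h(\cdot,\eta_l)\equiv0$ on $\Gamma_j$ for $l\ne j$. On the other hand $h(\cdot,\eta_j)\not\equiv0$ on $\Gamma_j$, since $\Gamma_j$ contains a neighbour of $\eta_j$. The polynomials $h(\cdot,\eta_j)$ are therefore linearly independent, and $q\le\binom{D+t}{D}$.

By (9), each of these fibres contributes at most $J^{\dim\Sigma}\deg_{1,b}T$. This proves (8).

**Step 4: conclusion.** The set $H_y$ is covered by the fibres $T_y$ with $y\in Q(T)$. By (F3), (8) and (7),
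$$\sum_y\operatorname{hf}(H_y,M)\lesssim\sum_{T\in\mathcal T}\sum_{y\in Q(T)}\operatorname{vol}_JT_y\lesssim\frac{\operatorname{rk}H}{J^{e-1}} .$$
Since $\nu\lesssim J^{e-1}$, the proposition follows. ∎

## 5. Few vertices have large degree

**Proposition 5.1.** There is a constant $c>0$ with the following property. Let $J,B$ be positive integers with $JB^{e-1}\le cp$. If at least $32KJB^e$ vertices of $Q$ have degree at least $u$ in $E$, then
$$u\lesssim\frac{m}{JB}+KJ^{d-1}.$$

*Proof.* We may take $u$ to be a positive integer. After deleting vertices and edges, we may assume that $|Q|\ge32KJB^e$ and that every vertex of $Q$ has degree exactly $u$.

Put $b=C_1B+1$, with $C_1$ from Lemma 2.4. For small $c$, condition (3) holds. We use the notation of Section 4.

**Step 1: a densest variety.** Choose a variety $W\subset\Bbbk^e$ maximizing $\lambda=|Q\cap W|/\operatorname{vol}_BW$. Put $w=\operatorname{vol}_BW$ and $Q_W=Q\cap W$.

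Comparison with $\Bbbk^e$ gives $\lambda\ge32KJ$. So $W$ is not a point, and $w\ge B$. By maximality and Lemma 2.4,
$$|R|\le C_1\lambda\operatorname{hf}(R,C_1B)\qquad\text{for all }R\subset Q. \tag{10}$$

Consider the $u|Q_W|$ edges at $Q_W$. Discard those $(x,y)$ with $f(x,\cdot)\equiv0$ on $W$. Since $|Q_W|=\lambda w\ge KJB$, condition (S1) bounds their number by
$$K(m+|Q_W|)\le|Q_W|\Big(\frac m{JB}+K\Big).$$
Use Lemma 3.2 to partition the rest into $M$-blocks, discarding $O(KJ^{d-1}|Q_W|)$ more edges. If at least half the edges have been discarded, the proposition follows. So assume that the blocks contain at least $u|Q_W|/2$ edges.

**Step 2: a sample.** Put $l=\lceil w/(8C_1)\rceil\le w$. Make $J$ batches of $l$ draws from $Q_W$, all uniform and independent.

Call a draw *redundant* if every polynomial of degree at most $C_1B$ that vanishes on the earlier draws of its batch also vanishes at it. Given the earlier draws, the set $R\subset Q_W$ of redundant outcomes has $\operatorname{hf}(R,C_1B)\le l-1$. By (10), $|R|\le\lambda w/8$. So each draw is redundant with probability at most $1/8$. The nonredundant draws of a batch form a $(b-1)$-independent set.

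Call a block at a draw *spoiled* if some other draw is full on its variety. Condition on the value of the given draw. By Lemma 3.2, each of its blocks is spoiled with probability at most $4KJl/(\lambda w)\le1/8$.

Let $H$ be the set of edges in unspoiled blocks at nonredundant draws. A vertex drawn twice has only spoiled blocks, so no edge is counted twice. In expectation, each draw contributes at least $u/2-u/8-u/8$ edges. Fix an outcome with
$$|H|\ge Jlu/4\gtrsim Jwu. \tag{11}$$

Suppose $H^*\subset H$ contains, from each block, either no edges or at least half of them. Then $H^*$ satisfies (H1) and (H2), with $\Gamma_z$ the variety of the block containing $z$.

**Step 3: pruning.** Put $\varepsilon=c_0/4$. Let $R$ be a new random subset of $Q$, containing each vertex independently with probability $\varepsilon$. For $H'\subset H$ define
$$r_x(H',R)=\operatorname{rk}\big(H'\cap(\{x\}\times R)\big),\qquad \Phi(H')=\sum_{x\in P}\mathbb E\,r_x(H',R).$$
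The *gain* of an edge $(x,y)\in H'$ is
$$\mathbb E\big[r_x(H',R\cup\{y\})-r_x(H',R\setminus\{y\})\big].$$
Deleting an edge lowers $\Phi$ by exactly $\varepsilon$ times its gain. By Lemma 4.1, $\Phi(H)\lesssim m\nu w/B$.

Starting from $H$, apply the following operations for as long as possible.

1. Delete an edge whose current gain is at least $\varepsilon\nu$.
2. If a block still has edges, but fewer than half of its original ones, delete the rest of it.

Operation 1 deletes at most $\Phi(H)/(\varepsilon^2\nu)\lesssim mw/B$ edges in total. Operation 2 deletes no more edges in total than operation 1.

**Step 4: no edge survives.** Suppose that the final set $H^*$ is nonempty. For each $y$, choose a maximal $M$-independent subset of $H^*_y$. Let $H^0$ be the set of corresponding edges. Proposition 4.3 gives
$$\operatorname{rk}H^*\ge c_0\nu|H^0|>0. \tag{12}$$

Each $S^{[\gamma]}(\cdot,y)$ has degree at most $M$. So the functionals of the edges of $H^*$ at $y$ are spanned by those of the edges of $H^0$ at $y$. In particular,
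$$\operatorname{rk}\big(H^*\cap(P\times R)\big)\le\nu\,|H^0\cap(P\times R)| .$$

Start with the functionals of $H^*\cap(P\times R)$, and add the remaining edges of $H^0$ one at a time. This produces the span of all the functionals of $H^*$. When $(x,y)$ is added, the functionals of $H^*\cap(\{x\}\times R)$ are already present. Therefore, for every $R$,
$$\operatorname{rk}H^*\le\nu\,|H^0\cap(P\times R)|+\sum_{(x,y)\in H^0}\big[r_x(H^*,R\cup\{y\})-r_x(H^*,R\setminus\{y\})\big].$$
Every gain in $H^*$ is less than $\varepsilon\nu$. Taking expectations gives $\operatorname{rk}H^*\le2\varepsilon\nu|H^0|$, contradicting (12).

So every edge of $H$ was deleted, and $|H|\lesssim mw/B$. With (11), this gives $u\lesssim m/(JB)$. ∎

## 6. Proofs of the main results

**Proof of Theorem 2.** By Lemma 3.1 we may work in the standard setting. Put $\mu=m/K$. If $\mu<1$, then $|E|\le Kn$, so assume $\mu\ge1$.

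Let $u_1\ge\dots\ge u_n$ be the degrees of the vertices of $Q$. Apply Lemma 3.3 with $J=\lceil\mu^{1/d}\rceil$. It shows that the indices $j\le32K\mu^{1/d}$ contribute $O(Km)$ edges.

For a larger index $j$, put $q=j/(32K)>\mu^{1/d}$ and
$$U=1+\Big(\frac{\mu^e}{q}\Big)^{\frac{d-1}{de-1}}+\frac{\mu}{cp}+\Big(\frac{\mu^{e-1}}{cp}\Big)^{\frac{d-1}{de-d-1}} .$$
Since $q>\mu^{1/d}$, the second term is at least $\mu/q$.

We claim that $u_j\lesssim KU$. This is trivial if $U\ge\mu$. Otherwise define real numbers
$$J=\min\{U^{1/(d-1)},\ \mu/U\}\ge1,\qquad B=\frac{\mu}{UJ}\ge1 .$$
If $J=\mu/U$, then $B=1$ and $J\le\min(q,cp)$. If $J=U^{1/(d-1)}$, then $B=\mu/J^d$, so
$$JB^e=\frac{\mu^e}{J^{de-1}}\le q,\qquad JB^{e-1}=\frac{\mu^{e-1}}{J^{de-d-1}}\le cp .$$
In both cases, Proposition 5.1 applies to $\lfloor J\rfloor$ and $\lfloor B\rfloor$. It gives
$$u_j\lesssim\frac{K\mu}{JB}+KJ^{d-1}\le2KU .$$

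Now sum over $j$. Since $\frac{d-1}{de-1}<1$, the second term of $U$ contributes
$$\lesssim Kn\Big(\frac{K\mu^e}{n}\Big)^{\frac{d-1}{de-1}}=K^{\frac{d+e-2}{de-1}}m^{\frac{e(d-1)}{de-1}}n^{\frac{d(e-1)}{de-1}} .$$
The other three terms contribute, up to constants, $Kn$ and the last two terms of (2). ∎

**Proof of Theorem 1.** Estimate (1) is (2) with $K$ bounded.

For (a), by symmetry assume $n\le p$. Then $mn/p\le m$. Define
$$\psi(i)=n\,(m^i/n)^{\frac{d-1}{di-1}} .$$
Its logarithm is a fractional linear function of $i$ with no pole in $[1,\infty)$, so $\psi$ is monotone there. The last term of (1) is at most
$$\psi(e-1)\le\max\{\psi(1),\psi(e)\}\le Z_{d,e}(m,n).$$

For (b), by symmetry assume $e=2$. The last term of (1) then equals $mn/p$.

For (c), the last term of (1) equals the expression displayed in (c). It is at least $n^2/p$ when $n\le p^d$. It is at most $n^{2d/(d+1)}$ exactly when $n\le p^{1+1/d}$. ∎

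**Proof of Corollary 3.** Identify polynomials in $y_1,y_2$ of degree at most $t$ with $\Bbbk^D$, where $D=\binom{t+2}{2}$. Fix two monomials of degree at most $t$. Consider the tuples $(\alpha,\phi,\psi,\theta)\in\Bbbk^s\times\Bbbk^D\times\Bbbk^D\times\Bbbk$ such that:

* $f(\,\cdot\,;\alpha)=\phi\psi$;
* the first monomial has coefficient $1$ in $\phi$;
* $\theta$ times the coefficient of the second monomial in $f(\,\cdot\,;\alpha)$ equals $1$.

By unique factorization, this algebraic set has finite fibres over $\alpha$, so its dimension is at most $s$. By (F1), its degree is $O_{s,t}(1)$. Linear projection increases neither dimension nor degree.

Project to $\phi$, take the closure, and take the union over the choices of monomials. The result is an algebraic set $X\subset\Bbbk^D$ of dimension at most $s$ and bounded degree. It contains an irreducible equation of each of our curves.

Choose one such equation for each curve. The incidence graph is defined by the single equation $\phi(y)=0$. By Bézout's theorem it is $K_{k,k}$-free for $k=t^2+1$. Apply Theorem 2 over $\Bbbk$ with $d=s$ and $e=2$, taking the $n$ curves as the first vertex class and the $m$ points as the second. ∎
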